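\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{remark}{\scshape Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\DD{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\En{{\mathscr E}}
\def\Di{{\mathscr D}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\div{\operatorname{div}}
\def\Gp{\Gamma_{\operatorname{perm}}}
\def\Gb{\Gamma_{\operatorname{bot}}}

\title{Global well-posedness and decay to equilibrium for the Muskat problem with discontinuous permeability and large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We study the one-phase Muskat problem in a periodic porous medium whose permeability is constant above a fixed graph $x_n=-1+f(x')$ and only measurable below it. For a two-valued permeability in the plane, Granero-Belinch\'on \& Shkoller proved global existence when $f=0$ and the initial interface is small in $H^2$. We remove the smallness assumption, in every dimension. Over a horizontally layered medium, every $C^1$ graph generates a unique global solution, which is analytic for positive time and decays at the optimal exponential rate. The same holds for arbitrary $f$, with no bound on the amplitude or the slope, once the initial graph clears the heterogeneous region by a universal distance. In the plane this distance is less than a tenth of the period. Some such condition is needed: we show that smooth solutions can turn, and that they can collide with the permeability interface in finite time. Nevertheless, for arbitrary data, every weak solution converges exponentially to equilibrium. It becomes an analytic graph in finite time if the equilibrium level lies above the heterogeneous region.

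\vspace{.2in}
\tableofcontents

\section{Introduction}
\subsection{The Muskat problem}
Let $n\ge2$ and $\TT=(\RR/2\pi\mathbb Z)^{n-1}$, and write $x=(x',x_n)$. The porous medium lies above the impervious bottom $\Gb=\TT\times\{-2\}$. Given a continuous function $f>-1$ on $\TT$, we set
\[
F=-1+f,\qquad m=\max F,
\]
\[
\Omega^-=\{-2<x_n<F(x')\},\qquad \Gp=\{x_n=F(x')\},\qquad \HH=\{x_n>F(x')\}.
\]
The permeability is any measurable function $\beta$ such that
\begin{equation}\label{beta}
0<\beta_0\le\beta\le\beta_1<\infty,\qquad \beta=\beta^+\ \text{(a constant) in }\HH .
\end{equation}
We call $\beta$ \emph{two-valued} if it also equals a constant $\beta^-$ in $\Omega^-$.

The fluid occupies $\Omega_{h(t)}=\{-2<x_n<h(x',t)\}$, and the region above the free boundary $\Gamma(t)=\{x_n=h(x',t)\}$ is dry. With unit density, viscosity and gravity, the equations are
\begin{subequations}\label{muskat}
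\begin{alignat}{2}
u=-\beta\nabla(p+x_n),\quad \div u&=0\qquad&&\text{in }\Omega_{h(t)},\\
p&=0&&\text{on }\Gamma(t),\\
u\cdot e_n&=0&&\text{on }\Gb,\\
h_t&=u\cdot(-\nabla h,1)\qquad&&\text{on }\Gamma(t).
\end{alignat}
\end{subequations}
Equations (\ref{muskat}a--c) are understood in the $H^1$ sense, so they include the transmission conditions on $\Gp$. For a Lipschitz function $h$, we denote their solution, extended by zero, by $p_h$. We define $p_\Omega$ in the same way for a Lipschitz domain $\Omega$ containing a layer adjacent to $\Gb$.

A Lipschitz function $h$ is \emph{admissible} if $h>F$ and $p_h>0$ on $\overline{\Omega^-}$. Then $p_h>0$ in all of $\Omega_h$. The sign condition is automatic if $\min h>m$, and also if $\beta$ is two-valued with $\beta^-\le\beta^+$ (Lemma \ref{admissible}). A \emph{classical solution} on $[0,T)$ is a continuous function $h$ such that each $h(t)$ is admissible, $\nabla h$ is bounded on compact subintervals of $[0,T)$, $h\in C^1((0,T);C^k(\TT))$ for all $k$, and \eqref{muskat} holds for $t>0$.

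To follow the fluid past a singularity, we use the weak formulation of the evolution dam problem \cite{Gi,Car}. Let $\chi_0$ be measurable, with values in $[0,1]$ and positive integral, and suppose that it vanishes for $x_n>b$. Fix $R\ge b+1$ and let $\DD=\TT\times(-2,R)$. A \emph{weak solution} on $[0,T)$ is a pair $(\chi,p)$ such that $\chi$ is weakly continuous in $L^2(\DD)$, $\chi(0)=\chi_0$, $p\in L^2_{\rm loc}([0,T);H^1(\DD))$, and
\begin{subequations}\label{weak}
\begin{gather}
0\le\chi\le1,\qquad p\ge0,\qquad (1-\chi)p=0,\\
\frac{d}{dt}\int_\DD\chi\zeta=-\int_\DD\beta(\nabla p+\chi e_n)\cdot\nabla\zeta\qquad\text{for all }\zeta\in H^1(\DD).
\end{gather}
\end{subequations}
A classical solution yields the weak solution $(\one_{\Omega_{h(t)}},p_{h(t)})$. The \emph{equilibrium level} $\bar h$ is defined by $\int\chi_0=|\TT|(\bar h+2)$. For a graph, it is the mean of $h_0$.

\subsection{A brief history of global results}
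For constant permeability, local well-posedness of the one-phase problem was proved in $H^2$ by Cheng, Granero-Belinch\'on \& Shkoller \cite{CGS}, and in all subcritical Sobolev spaces by Alazard, Meunier \& Smets \cite{AMS} and Nguyen \& Pausader \cite{NP}. In infinite depth there is also a theory for large data. Dong, Gancedo \& Nguyen \cite{DGN,DGN3} constructed unique global Lipschitz solutions, and Nguyen \cite{Ng} proved their exponential decay in the plane. Alazard \& Koch \cite{AK} proved global smoothness for subcritical data and eventual analyticity for general data. In these works the slope is controlled by comparing a solution with its horizontal and vertical translates. A permeability jump destroys this invariance.

For discontinuous permeability, the closest work is that of Granero-Belinch\'on \& Shkoller \cite{GS}, who treat \eqref{muskat} with $n=2$ and $\beta$ two-valued. Their Theorem 1 gives a local solution
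\begin{equation}\label{GSclass}
h\in C([0,T];H^2)\cap L^2(0,T;H^{2.5})
\end{equation}
when $f\in H^{2.5}$, $h_0\in H^2$ has zero mean, $h_0>F$, and the Rayleigh--Taylor (RT) condition $-\p p/\p N>0$ holds on $\Gamma(0)$, where $N$ is the upward normal. Their Theorem 2 gives global existence and exponential decay when $f=0$ and $\|h_0\|_{H^2}$ is small. They ask whether $\Gamma(t)$ can reach $\Gp$ in finite time, and whether a dry zone can form in $\Omega^-$.

For two fluids and a flat permeability jump, global results under size restrictions are due to Patel \& Shankar \cite{PS} and Alonso-Or\'an \& Granero-Belinch\'on \cite{AG}. Turning waves for two fluids were discovered by Castro, C\'ordoba, Fefferman, Gancedo \& L\'opez-Fern\'andez \cite{CCFGL}, and were studied in the presence of a permeability jump in \cite{BCG,GG}.

\subsection{Methodology}
We first construct a weak solution and then prove that it is regular. In $\HH$, the integral of the pressure along freely falling trajectories solves an obstacle problem. This is the transform of Baiocchi \cite{Ba} and Elliott \& Janovsk\'y \cite{EJ}. We take its use in the falling frame, together with Caffarelli's regularity theory, from Alazard \& Koch \cite{AK}. The transform gives no information in $\Omega^-$, and two further ingredients are needed.

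The first replaces translation invariance. We show that the slope of $h$ stays bounded as long as $\p_np\le-c<0$ on a single hypersurface between $\Gp$ and $\Gamma(t)$. This inequality says that the fluid there descends more slowly than in free fall. In a layered medium it follows from a maximum principle for the vertical flux. In an arbitrary medium it follows from two facts: the total mass of the measure $\Delta p$ on $\Gamma(t)$ does not depend on $h$, and the lower region cannot reflect more Dirichlet energy than it receives.

The second is an energy-energy dissipation inequality that holds for every weak solution, whatever the geometry of the wet region. Two De Giorgi iterations turn the resulting decay of the energy into uniform convergence of the free boundary.

\subsection{The main results}
We assume \eqref{beta} throughout.

\begin{theorem}[Local well-posedness for $C^1$ data]\label{local}
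Let $h_0\in C^1(\TT)$ be admissible. Then \eqref{muskat} has a unique maximal classical solution $h$, defined on an interval $[0,T^*)$. For $0<t<T^*$, $h(t)$ is real-analytic and the RT condition holds. Every weak solution with datum $\one_{\Omega_{h_0}}$ coincides with this solution on $[0,T^*)$. If $T^*<\infty$, then at least one of the following occurs as $t\uparrow T^*$:
\begin{equation}\label{alternatives}
\limsup\|\nabla h(t)\|_{L^\infty}=\infty,\qquad \lim\min_\TT\,(h(t)-F)=0,\qquad \liminf\min_{\overline{\Omega^-}}p_{h(t)}=0 .
\end{equation}
If $\min h_0>m$, only the first is possible.
\end{theorem}

For $\bar h>m$, the decay rate of the linearized problem is the Steklov eigenvalue
\begin{equation}\label{lambda}
\lambda=\min\Big\{\int_{-2<x_n<\bar h}\beta|\nabla\Phi|^2\ :\ \int_\TT\Phi(\cdot,\bar h)=0,\ \int_\TT\Phi(\cdot,\bar h)^2=1\Big\}>0 .
\end{equation}

\begin{theorem}[Global well-posedness for large data]\label{global}
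There is a constant $d_n$ depending only on $n$, with $d_2=3/5$, for which the following holds. Let $h_0\in C^1(\TT)$ satisfy $d:=\min h_0-m>0$, and assume one of the conditions
\begin{itemize}
\item[\rm(a)] $\beta$ depends only on $x_n$;
\item[\rm(b)] $d\ge d_n$;
\item[\rm(c)] $\max h_0-\min h_0<2d$.
\end{itemize}
Then $T^*=\infty$, $\sup_{t\ge0}\|\nabla h(t)\|_{L^\infty}<\infty$, and for every $k$
\begin{equation}\label{sharpdecay}
\|h(t)-\bar h\|_{C^k(\TT)}\le C_k\,e^{-\lambda t}
\end{equation}
for all $t\ge1$.
\end{theorem}

\begin{remark}\label{remH2}
In the setting of \cite{GS}, with $f=0$, case (a) applies to every $h_0\in H^2$ of zero mean with $h_0>-1$. The RT condition holds automatically, the solution belongs to $C([0,\infty);H^2)\cap L^2(0,\infty;H^{2.5})$, and
\[
\|h(t)\|_{H^2}\le C(h_0,\beta^\pm)e^{-\lambda t},\qquad \lambda=\frac{\beta^+(\beta^++\beta^-)\tanh1}{\beta^++\beta^-\tanh^21}.
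\]
Thus the global existence and decay of \cite[Theorem 2]{GS} hold with no smallness assumption. Cases (b) and (c) give the same conclusion, with $\lambda$ as in \eqref{lambda}, for every $f\in H^{2.5}$. See Section \ref{secH2}.
\end{remark}

\begin{theorem}[Decay to equilibrium for arbitrary data]\label{decay}
For every $\chi_0$ as above there is a weak solution on $[0,\infty)$. There are constants $C,\gamma>0$ such that every such solution satisfies
\begin{equation}\label{front}
\chi(t)=1\ \text{ for }x_n<\bar h-Ce^{-\gamma t},\qquad \chi(t)=0\ \text{ for }x_n>\bar h+Ce^{-\gamma t}.
\end{equation}
If $\bar h>m$, then after a finite time the solution is a classical solution $h$, with $h(t)$ real-analytic, and \eqref{sharpdecay} holds. The rate $\lambda$ is optimal: for every $\bar h>m$ there is a smooth $h_0$ of mean $\bar h$ for which $\|h(t)-\bar h\|_{L^2}\ge ce^{-\lambda t}$ for all $t\geq 0$, with $c>0$.
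\end{theorem}

One might hope that Theorem \ref{global} holds for all admissible data, or at least whenever $d>0$. Both statements are false.

\begin{theorem}[Collision and turning]\label{singular}
Let $n=2$ and let $\beta$ be two-valued.
\begin{itemize}
\item[\rm(a)] For all $\beta^\pm>0$ there are a smooth $f$ and a smooth admissible $h_0$ of zero mean such that $T^*<\infty$ and $\min(h(t)-F)\to0$ as $t\uparrow T^*$. Every global weak solution with this datum vanishes, for all large times, on a fixed non-empty open subset of $\Omega^-$.
\item[\rm(b)] Let $f\in C^{1,1/2}$ be non-constant and let $\bar h>m$. If $\beta^-/\beta^+$ is large enough, there is a smooth $h_0$ of mean $\bar h$, with $\min h_0>m$, such that $T^*<\infty$ and $\limsup_{t\uparrow T^*}\|\p_1h(t)\|_{L^\infty}=\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (a) answers both questions of \cite{GS} affirmatively, the second one for weak solutions. More generally, \eqref{front} shows that whenever $\bar h<m$, the classical solution breaks down and a dry zone forms in $\Omega^-$.
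\end{remark}

\begin{remark}
We do not claim that the constants $3/5$ and $2$ in Theorem \ref{global} are optimal. When $\beta^->\beta^+$ and $\min h_0\le m$, Theorem \ref{local} assumes that the initial pressure is positive, whereas \cite{GS} assumes only the RT condition. When $\min h_0>m$, Lemmas \ref{pressure} and \ref{stability} give uniqueness and continuous dependence of the weak solution for all time. In the remaining cases we do not address uniqueness after $T^*$.
\end{remark}

\subsection{Notation}
Rescaling time, we assume from now on that $\beta^+=1$. We write $\nabla'$ for the gradient in $x'$, and
\[
\phi=p+x_n .
\]
Since $\nabla p=0$ a.e.\ on $\{p=0\}$, a weak solution satisfies $\nabla p+\chi e_n=\chi\nabla\phi$. Integrals of functions of $x$ with no stated domain are over $\DD$. A function $g$ is \emph{$L$-monotone} in an open set if $\xi\cdot\nabla g\le0$ there, as a distribution, whenever $\xi_n\ge L|\xi'|$. The non-constant $L$-monotone indicator functions in $\TT\times\RR$ are exactly those of subgraphs of $L$-Lipschitz functions. The positive constants $c$ and $C$ may change from line to line.

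\section{The Muskat problem in the weak formulation}
\subsection{Constructing weak solutions}
\begin{lemma}[Existence]\label{existence}
Problem \eqref{weak} has a solution on $[0,\infty)$.
\end{lemma}
\begin{proof}
We use the usual penalization. Let $\Theta_\eps(s)=\min(1,s_+/\eps)$ and $B_\eps(s)=\eps s+\Theta_\eps(s)$. Since $B_\eps$ is bi-Lipschitz, the problem
\[
\p_tB_\eps(p_\eps)=\div\big(\beta(\nabla p_\eps+\Theta_\eps(p_\eps)e_n)\big),\qquad p_\eps(0)=\eps\chi_0,
\]
with zero flux on $\p\DD$, is uniformly parabolic. It has a global solution in $L^2_{\rm loc}([0,\infty);H^1)$, obtained by implicit time discretization as in \cite{AL}. Testing with $\min(p_\eps,0)$ gives $p_\eps\ge0$. Testing with $p_\eps$ gives
\[
\sup_{t\le T}\eps\|p_\eps\|_{L^2}^2+\int_0^T\|\nabla p_\eps\|_{L^2}^2\,dt\le C(1+T).
\]
By conservation of mass, $\int\Theta_\eps(p_\eps)\le(1+\eps^2)\int\chi_0\le|\DD|-|\TT|/2$ for small $\eps$. Hence $|\{p_\eps(t)<\eps\}|\ge|\TT|/2$, and Poincar\'e's inequality bounds $p_\eps$ in $L^2(0,T;H^1)$.

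Moreover, $B_\eps(p_\eps)$ is bounded in $L^\infty(0,T;L^2)\cap H^1(0,T;(H^1)')$. Along a subsequence and for every $T$, we therefore have $p_\eps\rightharpoonup p$ in $L^2(0,T;H^1)$ and $B_\eps(p_\eps)\to\chi$ in $C([0,T];(H^1)')$. The function $\chi$ is also the weak limit of $\Theta_\eps(p_\eps)$. Finally,
\[
\int_0^T\!\!\int p(1-\chi)=\lim_{\eps\to0}\int_0^T\!\!\int p_\eps\big(1-\Theta_\eps(p_\eps)-\eps p_\eps\big)=0 .\qedhere
\]
\end{proof}

\subsection{The pressure}
For any weak solution, $\chi$ belongs to $H^1_{\rm loc}([0,T);(H^1)')$. Hence, at almost every $t>0$, (\ref{weak}a) holds and (\ref{weak}b) holds for all $\zeta$ with a classical derivative. We call such times \emph{regular}. The argument for \eqref{compl} below is familiar from density-constrained flows; see \cite{MRS,GKM}.

\begin{lemma}[Pressure equation and maximum principle]\label{pressure}
At every regular time, $\Delta p\ge0$ in $\HH\cap\DD$,
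\begin{equation}\label{compl}
\int\beta(\nabla p+\chi e_n)\cdot\nabla\zeta=0\qquad\text{for all }\zeta\in H^1(\DD)\text{ with }(1-\chi)\zeta=0,
\end{equation}
and, for every Lipschitz, piecewise $C^1$ function $g$,
\begin{equation}\label{lyap}
\frac d{dt}\int\chi\,g(x_n)=-\int\beta\chi\,g'(\phi)|\nabla\phi|^2 .
\end{equation}
If $\one_{\{x_n<a\}}\le\chi\le\one_{\{x_n<b\}}$ at some time, with $b<R$, then the same is true at all later times, and at later regular times
\begin{equation}\label{pbounds}
(a-x_n)_+\le p\le(b-x_n)_+ .
\end{equation}
\end{lemma}
\begin{proof}
If $\zeta\ge0$ and $(1-\chi(t))\zeta=0$, then $s\mapsto\int\chi(s)\zeta$ is maximal at $s=t$, so its derivative vanishes. Splitting a general $\zeta$ into positive and negative parts gives \eqref{compl}. The choice $\zeta=g(\phi)-g(x_n)$, combined with (\ref{weak}b), gives \eqref{lyap}.

Next take $\zeta=\eta\min(p/\eps,1)$ with $0\le\eta\in C_c^\infty(\HH\cap\DD)$. Then $\int\chi\p_n\zeta=\int\p_n\zeta=0$, so $\int\min(p/\eps,1)\nabla p\cdot\nabla\eta\le0$. Letting $\eps\to0$ gives $\Delta p\ge0$.

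By \eqref{lyap}, the non-negative quantities $\int\chi(x_n-b)_+$ and $\int(1-\chi)(a-x_n)_+$ do not increase. This proves the bounds on $\chi$. We may then use $\zeta=(p-(b-x_n)_+)_+$ and $\zeta=(a-\phi)_+$ in \eqref{compl}. In each case we obtain $\int\beta|\nabla\zeta|^2=0$. Since $\zeta=0$ for $x_n>b$, \eqref{pbounds} follows.
\end{proof}

In particular, $\chi$ and $p$ vanish near $x_n=R$. We extend them by zero, and the choice of $R$ plays no role.

\begin{lemma}[Continuity of the pressure]\label{continuity}
Let $\Omega\subset\{x_n<b\}$ be a Lipschitz domain containing a layer adjacent to $\Gb$. Let $0\le\chi_j\le\one_{\{x_n<b\}}$ and $p_j\in H^1(\DD)$ satisfy $(1-\chi_j)p_j=0$ and \eqref{compl}. Suppose that $\chi_j\rightharpoonup\one_\Omega$, and that $\chi_j=1$ on any given compact subset of $\Omega\cup\Gb$ for large $j$. Then $p_j\to p_\Omega$ weakly in $H^1(\DD)$ and locally uniformly in $\Omega\cup\Gb$.
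\end{lemma}
\begin{proof}
The choice $\zeta=p_j$ bounds $p_j$ in $H^1$. A weak limit point is a strong limit point in $L^2$, so it vanishes a.e.\ outside $\Omega$. As $\Omega$ is Lipschitz, its trace on $\p\Omega\setminus\Gb$ is zero. Test functions with compact support in $\Omega\cup\Gb$ are allowed in \eqref{compl} for large $j$, so the limit is $p_\Omega$. On compact subsets of $\Omega\cup\Gb$, the difference $p_j-p_\Omega$ solves the homogeneous equation. The local $L^2$--$L^\infty$ estimate completes the proof.
\end{proof}

In particular, if $h$ is admissible, so is every Lipschitz function that is uniformly close enough to $h$.

\begin{lemma}[Admissible graphs]\label{admissible}
A Lipschitz function $h>F$ is admissible if $\min h>m$, or if $\beta$ is non-decreasing in $x_n$.
\end{lemma}
\begin{proof}
The maximum principle gives $p_h+x_n\ge\min h$. This proves the first claim and shows that $p_h>0$ on $\Gb$ in all cases. If $\p_n\beta\ge0$, then $\div(\beta\nabla p_h)=-\p_n\beta\le0$ in $\Omega_h$, and the strong maximum principle applies.
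\end{proof}

\subsection{The obstacle problem}
For $0\le s<t$ and $x\in\HH$, define
\[
w_{s,t}(x)=\int_s^tp(x+(t-r)e_n,r)\,dr,\qquad \chi_{s,t}(x)=\chi(x+(t-s)e_n,s).
\]

\begin{lemma}[The Baiocchi transform]\label{baiocchi}
The function $w=w_{s,t}\ge0$ belongs to $C^{1,\alpha}_{\rm loc}(\HH)$ for all $\alpha<1$, and a.e.\ in $\HH$
\begin{equation}\label{obstacle}
\Delta w=\chi(t)-\chi_{s,t}=(1-\chi_{s,t})\one_{\{w>0\}} .
\end{equation}
In particular, $\chi(t)\ge\chi_{s,t}$ in $\HH$.
\end{lemma}
\begin{proof}
Let $\eta\in C_c^\infty(\HH)$. For $r\in[s,t]$, the function $\eta(x-(t-r)e_n)$ is supported in $\HH$, where $\beta=1$. Use it as a time-dependent test function in (\ref{weak}b). Its time derivative cancels the gravity term, and integration in $r$ gives the first equality. Thus $w\in W^{2,q}_{\rm loc}$ for all $q<\infty$.

Since $\Delta p\ge0$, the first equality shows that $\chi(t)\ge\chi_{r,t}$ for each $r<t$. With (\ref{weak}a), this gives $(1-\chi(t))w=0$. On the other hand, $\Delta w=0$ a.e.\ on $\{w=0\}$. The second equality follows.
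\end{proof}

\section{\emph{A priori} estimates}
In this section $(\chi,p)$ is any weak solution.

\subsection{The lower region remains saturated}
\begin{lemma}[Saturation]\label{saturation}
If $\chi(s)=\one_{\Omega_h}$ with $h$ admissible, then $\chi(t)=1$ on $\{x_n<h-(t-s)\}$ for all small $t-s>0$.
\end{lemma}
\begin{proof}
In $\HH$ this follows from Lemma \ref{baiocchi}. Choose $\kappa>0$ with $p_h>2\kappa$ on $\overline{\Omega^-}$, and let $G(z)=\min(1,(z/\kappa-1)_+)$. The set $\{\kappa\le p_h\le2\kappa\}$ is a compact subset of $\Omega_h\cap\HH$. Hence $\chi(t)=1$ on it for small $t-s$.

At a regular time let $\zeta=G(p_h-p)$. This function vanishes outside $\Omega_h$, so $\int\beta(\nabla p_h+e_n)\cdot\nabla\zeta=0$. It equals $G(p_h)$ where $\chi<1$. Using \eqref{compl}, we find that
\begin{align*}
\frac d{dt}\int\chi\,G(p_h)&=-\int\beta(\nabla p+\chi e_n)\cdot\nabla\zeta\\
&=\int\beta\,G'(p_h-p)|\nabla(p_h-p)|^2+\int\beta(1-\chi)\,\p_nG(p_h).
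\end{align*}
The last integral is zero, so $\int\chi G(p_h)$ does not decrease. At time $s$ it already has its largest possible value. Therefore $\chi(t)=1$ on $\{p_h>\kappa\}\supset\overline{\Omega^-}$.
\end{proof}

\subsection{A stability estimate}
\begin{lemma}[Stability]\label{stability}
Let $(\chi_1,p_1)$ and $(\chi_2,p_2)$ be weak solutions with the same mass. Suppose that, on $[s,t]$, $\omega=\chi_1-\chi_2$ is supported in a fixed compact set $K\subset\HH\cap\DD$. Then
\[
\|\omega(t)\|_{(H^1)'}\le Ce^{C(t-s)}\|\omega(s)\|_{(H^1)'},
\]
where $C$ depends only on $K$, $\DD$ and the medium.
\end{lemma}
\begin{proof}
Let $\psi$ be the zero-mean solution of $-\div(\beta\nabla\psi)=\omega$ with zero flux on $\p\DD$. Then $\int\beta|\nabla\psi|^2$ is comparable to $\|\omega\|_{(H^1)'}^2$, and
\[
\frac12\frac d{dt}\int\beta|\nabla\psi|^2=-\int\omega(p_1-p_2)-\int\omega\,\p_n\psi .
\]
Here $\omega(p_1-p_2)=(1-\chi_2)p_1+(1-\chi_1)p_2\ge0$. In $\HH\cap\DD$ we have $\omega=-\Delta\psi$ and $\psi\in H^2_{\rm loc}$. If $\vartheta\in C_c^\infty(\HH\cap\DD)$ equals $1$ on $K$, then
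\[
-\int\omega\,\p_n\psi=\int\vartheta\,\Delta\psi\,\p_n\psi=\int\Big(\tfrac12\p_n\vartheta\,|\nabla\psi|^2-\p_n\psi\,\nabla\vartheta\cdot\nabla\psi\Big)\le C\int\beta|\nabla\psi|^2 .
\]
Gronwall's inequality concludes the proof.
\end{proof}

\subsection{Estimates for the slope}
\begin{lemma}[Cone of monotonicity]\label{cone}
Let $\sigma>F$ be continuous, let $L>0$, and let $w=w_{s,t}$. Suppose that
\begin{itemize}
\item[\rm(i)] $\chi_{s,t}$ is an $L$-monotone indicator function near $\{x_n\ge\sigma\}$;
\item[\rm(ii)] $\chi(t)=1$ near $\{x_n\le\sigma\}$;
\item[\rm(iii)] $|\nabla'w|<-L\,\p_nw$ on $\{x_n=\sigma\}$.
\end{itemize}
Then $\chi(t)=\one_{\Omega_h}$ for an $L$-Lipschitz function $h$.
\end{lemma}
\begin{proof}
Let $\xi\ne0$ be small with $\xi_n\ge L|\xi'|$, and set $W=w(\cdot+\xi)-w$ in $\{x_n\ge\sigma\}$. By (iii), $W\le0$ on $\{x_n=\sigma\}$. Also $W=0$ for large $x_n$. Where $W>0$ we have $w(\cdot+\xi)>0$, so \eqref{obstacle} and (i) give
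\[
\Delta W\ge\chi_{s,t}-\chi_{s,t}(\cdot+\xi)\ge0 .
\]
Hence $W\le0$, and $w$ is $L$-monotone in $\{x_n>\sigma\}$. So is $\chi(t)=\max(\chi_{s,t},\one_{\{w>0\}})$. By (ii), $\chi(t)$ is an $L$-monotone indicator function everywhere.
\end{proof}

\begin{lemma}[Propagation of the Lipschitz bound]\label{propagation}
Let $\chi(s)=\one_{\Omega_h}$, with $h$ admissible and $L$-Lipschitz. Suppose that, for some continuous $\sigma$ with $F<\sigma<h$,
\begin{equation}\label{conecond}
|\nabla'p_h|<-L\,\p_np_h\qquad\text{on }\{x_n=\sigma\}.
\end{equation}
Then, for all small $t-s>0$, $\chi(t)=\one_{\Omega_{h(t)}}$ with $h(t)$ admissible and $L$-Lipschitz.
\end{lemma}
\begin{proof}
By Lemmas \ref{saturation} and \ref{continuity}, $p(r)\to p_h$ uniformly near the graph of $\sigma$ as $r\downarrow s$ through regular times. These functions are harmonic there, so their gradients converge too. Thus $p(r)$ satisfies \eqref{conecond} on a fixed neighbourhood of the graph. Integrating in $r$ gives condition (iii) of Lemma \ref{cone}. Condition (i) holds by hypothesis, and (ii) holds by Lemma \ref{saturation}. Finally, weak continuity and the Lipschitz bound give $h(t)\to h$ uniformly, so $h(t)$ is admissible.
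\end{proof}

\subsection{Higher-order estimates}
We use two known results.
\begin{itemize}
\item[(R1)] Let $w\ge0$ solve $\Delta w=\one_{\{w>0\}}$ in a ball $B_r$ centred at a point of $\p\{w>0\}$. Suppose that $\{w=0\}$ contains the part in $B_r$ of an open circular cone with vertex at that point. Then, in a smaller ball, $w$ is $C^{1,1}$ and $\p\{w>0\}$ is a $C^{1,\alpha}$ hypersurface. The smaller radius and the norms depend only on $n$, $r$ and the aperture (Caffarelli \cite{Ca}). The hypersurface is real-analytic (Kinderlehrer \& Nirenberg \cite{KN}).
\item[(R2)] Let $U>0$ and $V$ be harmonic on one side of a $C^{k,\alpha}$ graph in a ball, $k\ge1$, and vanish on the graph. Then $\|V/U\|_{C^{k,\alpha}}\le C\|V\|_{L^\infty}$ up to the graph in a smaller ball. The constant depends only on $n,k,\alpha$, the radius, the norm of the graph and a lower bound for $U$ at an interior point (De Silva \& Savin \cite[Theorem 1.1]{DS}).
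\end{itemize}

\begin{lemma}[Smoothing]\label{smoothing}
Let $h$ be $L$-Lipschitz, let $\rho>0$, and let $S=\{x_n>h-\rho\}$. If $w\ge0$ and $\Delta w=\one_{\{w>0\}}=\one_{\{x_n<h\}}$ a.e.\ in $S$, then $h$ is real-analytic and
\[
\|\nabla h\|_{C^k}\le C(n,k,L,\rho)\min\big(1,\|\nabla'w\|_{L^2(S)}\big)\qquad\text{for all }k.
\]
\end{lemma}
\begin{proof}
By (R1), $h$ is analytic and bounded in $C^{1,\alpha}$, and $\nabla w$ is bounded near the graph. The derivatives $\p_jw$ are harmonic below the graph and vanish on it, so they are bounded in $C^{1,\alpha}$ up to the graph. There $D^2w=N\otimes N$. Hence $-\p_nw\ge c\,(h-x_n)$ in a strip of controlled width, and $\p_ih=-\p_iw/\p_nw$ on the graph for $i<n$.

As in \cite{DS}, repeated use of (R2) bounds $h$ in every $C^{k,\alpha}$. One more use bounds $\|\p_ih\|_{C^k}$ by the supremum of $|\p_iw|$ near the graph. Since $|\p_iw|$ is subharmonic in $S$, this supremum is at most $C\|\p_iw\|_{L^2(S)}$.
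\end{proof}

\section{Proof of Theorem \ref{local}: Local well-posedness}\label{seclocal}
Fix a global weak solution with datum $\one_{\Omega_{h_0}}$. Let $T^*$ be the supremum of the times $T$ such that, on $[0,T]$, $\chi(t)=\one_{\Omega_{h(t)}}$ with $h(t)$ admissible and uniformly Lipschitz. On $[0,T^*)$ the function $h$ is continuous, by the weak continuity of $\chi$. At regular times $p(t)=p_{h(t)}$, by \eqref{compl}. By Lemma \ref{baiocchi},
\begin{equation}\label{freefall}
t\mapsto h(x',t)+t\quad\text{is non-decreasing.}
\end{equation}

\subsection{Existence, continuation and uniqueness}
A positive harmonic function that vanishes on a Lipschitz graph is monotone in the vertical direction near the graph \cite[Lemma 11.12]{CS}. By the strong maximum principle, the monotonicity is strict. Hence every admissible $h$ satisfies \eqref{conecond} with $\sigma=h-\rho$, for some small $\rho$ and large $L$. Lemma \ref{propagation} now gives $T^*>0$.

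Suppose that $T^*<\infty$ and that none of the alternatives \eqref{alternatives} occurs. Then $h(t)$ converges uniformly to a Lipschitz function $h(T^*)>F$, which is admissible by Lemma \ref{continuity}. Lemma \ref{propagation} at $s=T^*$ contradicts the definition of $T^*$. If $\min h_0>m$, Lemma \ref{pressure} excludes the last two alternatives.

Suppose that another weak solution agrees with ours at a time $s<T^*$. By Lemma \ref{saturation}, both are saturated near $\overline{\Omega^-}$ for a short time. By Lemma \ref{stability}, they agree during that time. Weak continuity then shows that they agree on $[0,T^*)$.

\subsection{Regularity}\label{secreg}
Let $t_1\in(0,T^*)$ be so small that $h_0-t_1>F$. The function $w=w_{0,t_1}$ is positive and harmonic in $\{F<x_n<h_0-t_1\}$. We claim that it is also positive on the graph of $h_0-t_1$.

Suppose that $w(x_0)=0$ at a point of that graph. Since $w\ge0$ is $C^{1,1/2}$, we have $w\le C|x-x_0|^{3/2}$. Since $h_0$ is $C^1$, the subgraph contains truncated cones with vertex $x_0$ that are arbitrarily close to a half-space. Choose one whose positive homogeneous harmonic function has degree $\mu<3/2$. By comparison, $w\ge c|x-x_0|^\mu$ on its axis. This contradiction proves the claim.

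By \eqref{obstacle}, $h(t_1)>h_0-t_1$. Given $T<T^*$, \eqref{freefall} then provides $\rho>0$ such that
\[
h(t)-\rho>\max(h_0-t,F)\qquad\text{for }t_1\le t\le T.
\]
Lemma \ref{smoothing} applies to $w_{0,t}$. It shows that $h(t)$ is analytic and bounded in each $C^k$, uniformly on $[t_1,T]$.

By interpolation, $h$ is continuous in time with values in $C^k$. By Lemma \ref{continuity} and Schauder estimates, so is the trace of $\nabla p_{h(t)}$ on $\Gamma(t)$. Taking $\zeta=\zeta(x')$ in (\ref{weak}b) gives (\ref{muskat}d), and so $h\in C^1((0,T^*);C^k)$. The RT condition follows from Hopf's lemma. Classical solutions are weak solutions, so $h$ is the unique maximal one. \qed

\section{Proof of Theorem \ref{global}: Global well-posedness}
\subsection{A criterion for bounded slope}
\begin{lemma}[Slope criterion]\label{criterion}
Let $h$ be the solution of Theorem \ref{local}, let $t_1\in[0,T^*)$, and let $\sigma$ be continuous. Suppose that, for all $t\in[t_1,T^*)$, we have $F<\sigma<h(t)$ and
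\[
\p_np_{h(t)}\le-c_0<0,\qquad|\nabla'p_{h(t)}|\le C_0\qquad\text{on }\{x_n=\sigma\},
\]
where $C_0>0$. Then $\|\nabla h(t)\|_{L^\infty}\le L:=\max(\|\nabla h(t_1)\|_{L^\infty},2C_0/c_0)$ on $[t_1,T^*)$.
\end{lemma}
\begin{proof}
The set of times in $[t_1,T^*)$ at which $h(t)$ is $L$-Lipschitz is relatively closed and contains $t_1$. By Lemma \ref{propagation}, it contains an interval to the right of each of its points.
\end{proof}

Let $a=\min h_0=m+d$ and $b=\max h_0$. The datum is admissible by Lemma \ref{admissible}. For $0<t<T^*$ we have $a\le h\le b$ and $a\le\phi\le\max(b,x_n)$. Moreover, $\phi$ is subharmonic for $x_n>m$ and harmonic for $m<x_n<a$. In particular, $\nabla p$ is bounded on each level $x_n=z\in(m,a)$, uniformly in time. We shall find $z\in(m,a)$ and $c_0>0$, independent of time, such that
\begin{equation}\label{goal}
\p_n\phi\le1-c_0\qquad\text{on }\{x_n=z\}.
\end{equation}
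Lemma \ref{criterion} then bounds the slope, and Theorem \ref{local} gives $T^*=\infty$. Since $\bar h>m$, estimate \eqref{sharpdecay} will follow from Theorem \ref{decay} and the bounds of Section \ref{secreg} on compact time intervals.

\subsection{Layered media}\label{seclayer}
Assume (a), and let $v=\beta\,\p_n\phi$. Horizontal derivatives of $\phi$ solve the same equation as $\phi$. They are therefore locally in $H^1$, up to $\Gb$. We have
\[
\nabla'v=\beta\,\p_n\nabla'\phi,\qquad \p_nv=-\beta\,\Delta_{x'}\phi .
\]
Consequently $v$ is locally in $H^1$, and
\begin{equation}\label{dual}
\div(\beta^{-1}\nabla v)=0 .
\end{equation}
This computation is local: it applies near any point of the fluid around which $\beta$ depends only on $x_n$.

On $\Gb$ we have $v=0$. On $\Gamma(t)$, where everything is smooth, $v=1+\p_np\le1$. Hence $v\le1$ in $\Omega_{h(t)}$. In the slab $-2<x_n<a$ we now compare $v$ with a one-dimensional solution of \eqref{dual}, and obtain
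\[
v(x)\le\int_{-2}^{x_n}\beta\,\Big/\int_{-2}^a\beta .
\]
This gives \eqref{goal} for every $z\in(m,a)$.

\subsection{Arbitrary media and a universal gap}
Assume (b). In $\{x_n>m\}$ write $\Delta\phi=|\TT|\,\nu$, where $\nu\ge0$ is a measure supported in $\{x_n\ge m+d\}$. The flux of $\nabla\phi$ through a horizontal section is zero for $m<x_n<a$, and is $|\TT|$ for $x_n>b$. Thus $\nu$ is a probability measure.

For $0<y=x_n-m<d$ we have the expansion
\[
\phi=\text{const}+\sum_{k\in\mathbb Z^{n-1}\setminus\{0\}}\big(A_ke^{|k|y}+B_ke^{-|k|y}\big)e^{ik\cdot x'} .
\]
The non-zero modes of $\phi$ vanish for $x_n>b$. Green's formula with the harmonic function $e^{-|k|y-ik\cdot x'}$ therefore gives
\begin{equation}\label{Ak}
2|k|A_k=-\int e^{-|k|(\xi_n-m)-ik\cdot\xi'}\,d\nu(\xi),\qquad\text{so that}\qquad|A_k|\le\frac{e^{-|k|d}}{2|k|}.
\end{equation}
The periodic Poisson kernel $\sum_{k\in\mathbb Z^{n-1}}e^{-|k|s+ik\cdot x'}$ is positive for $s>0$. Hence
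\begin{equation}\label{incident}
\sum_{k\ne0}|k|A_ke^{|k|y+ik\cdot x'}=\frac12-\frac12\int\sum_{k\in\mathbb Z^{n-1}}e^{-|k|(\xi_n-x_n)+ik\cdot(x'-\xi')}\,d\nu(\xi)\le\frac12 .
\end{equation}

The coefficients $B_k$ depend on the medium, but they are controlled by the energy identity
\[
0\le\int_{x_n<m+y}\beta|\nabla\phi|^2=\int_{x_n=m+y}\phi\,\p_n\phi=|\TT|\sum_{k\ne0}|k|\big(|A_k|^2e^{2|k|y}-|B_k|^2e^{-2|k|y}\big).
\]
Letting $y\downarrow0$ gives $\sum|k||B_k|^2\le\sum|k||A_k|^2$. Combining this with \eqref{Ak}, \eqref{incident} and the Cauchy--Schwarz inequality, we obtain
\[
\p_n\phi(x',m+y)\le\frac12+\frac12\sqrt{S(d,y)},\qquad S(d,y)=\sum_{k\ne0}\frac{e^{-2|k|d}}{|k|}\ \sum_{k\ne0}|k|e^{-2|k|y}.
\]
The function $S(d,d)$ decreases to zero. Choose $d_n$ with $S(d_n,d_n)<1$. For $d\ge d_n$, \eqref{goal} then holds with $z$ close to $a$. When $n=2$,
\[
S(d,d)=\frac{4q}{(1-q)^2}\log\frac1{1-q},\qquad q=e^{-2d},
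\]
and $S(3/5,3/5)<0.89$.

\subsection{Arbitrary media and bounded oscillation}
Assume (c), and let $z\in(m,a)$. The function
\[
W(x',s)=\phi(x',z+s)-\phi(x',z-s),\qquad0<s<z-m,
\]
is subharmonic and vanishes at $s=0$. At $s=z-m$ it is at most $\max(b,2z-m)-a$. Comparison with a linear function of $s$ gives
\[
\p_n\phi(x',z)\le\frac{\max(b,2z-m)-a}{2(z-m)} .
\]
As $z\uparrow a$, the right-hand side tends to $\max(b-a,d)/(2d)<1$. This proves \eqref{goal}. \qed

\subsection{Data in $H^2$}\label{secH2}
We justify Remark \ref{remH2}. Since $H^2(\TT)\subset C^{1,1/2}$ and $p_{h_0}>0$, Hopf's lemma in $C^{1,\alpha}$ domains gives the RT condition at $t=0$. Hence \cite[Theorem 1]{GS} provides a solution in the class \eqref{GSclass}. It is admissible for a short time, so it is a weak solution and coincides with ours. For later times, the stated bounds follow from Section \ref{secreg} and \eqref{sharpdecay}.

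When $f=0$ and $\bar h=0$, separation of variables gives the Steklov eigenvalues
\[
\beta^+|k|\,\frac{(\beta^++\beta^-)\tanh|k|}{\beta^++\beta^-\tanh^2|k|}.
\]
They increase with $|k|$ by their variational characterization, so $\lambda$ corresponds to $|k|=1$.

\section{Proof of Theorem \ref{decay}: Decay to equilibrium}
Existence is Lemma \ref{existence}. Let $(\chi,p)$ be any global weak solution, and set $\chi_\infty=\one_{\{x_n<\bar h\}}$ and $p_\infty=(\bar h-x_n)_+$. The energy and its dissipation are
\[
\En(t)=\int(\chi-\chi_\infty)(x_n-\bar h)=\int|\chi-\chi_\infty|\,|x_n-\bar h|,\qquad \Di(t)=\int\beta\chi|\nabla\phi|^2 .
\]
For a graph, $\En=\frac12\|h-\bar h\|_{L^2}^2$. Mass is conserved, and \eqref{lyap} gives $\frac d{dt}\En=-\Di$.

\subsection{The energy-energy dissipation inequality}
\begin{lemma}[Coercivity of the dissipation]\label{coercive}
At every regular time, $\En+\|p-p_\infty\|_{L^2}^2\le C\Di$, where $C=C(n,\beta_0,R,\bar h)$.
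\end{lemma}
\begin{proof}
Write $y=x_n+2\in(0,\ell)$, with $\ell=R+2$. For a.e.\ $x'$, the function $p(x',\cdot)$ belongs to $H^1(0,\ell)$ and vanishes at $\ell$. Let $y_0$ be its first zero, and set
\[
H(x')=\int_0^\ell\chi\,dy,\qquad D(x')=\int_0^\ell\chi(1+p_y)^2dy,\qquad\mu(x')=\int_{y_0}^\ell\chi\,dy .
\]
Since $\chi=1$ on $(0,y_0)$, we have $H=y_0+\mu$. Since $\chi p_y=p_y$ and $\int_{y_0}^\ell p_y\,dy=0$, we have $D\ge\mu$. Therefore
\begin{equation}\label{column}
\int_0^\ell|\chi-\one_{\{y<H\}}|\,dy=2\int_H^\ell\chi\,dy\le2\mu\le2\min(D,\ell).
\end{equation}
The identity $p(y)=\int_y^\ell\chi-\int_y^\ell\chi(1+p_y)$ now gives
\begin{equation}\label{columnp}
|p-(H-y)_+|\le3\sqrt{\ell D}.
\end{equation}

Let $P(x')=\int_0^\ell p\,dy$. Then $\|P-H^2/2\|_{L^2}^2\le C\Di$ by \eqref{columnp}. Also $\|\nabla P\|_{L^2}^2\le C\Di$, because $\nabla'p=\chi\nabla'\phi$. Let $H_*^2$ be the mean of $H^2$. Poincar\'e's inequality gives $\|H^2-H_*^2\|_{L^2}^2\le C\Di$. The mean of $H$ is $\bar H=\bar h+2$, and $H_*\ge\bar H>0$. Hence
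\[
\|H-\bar H\|_{L^2}\le\|H-H_*\|_{L^2}\le\bar H^{-1}\|H^2-H_*^2\|_{L^2}\le C\sqrt\Di .
\]
Together with \eqref{columnp}, this bounds $p-p_\infty$. Finally,
\[
\En=\tfrac12\|H-\bar H\|_{L^2}^2+\int(\chi-\one_{\{y<H\}})(y-\bar H)\le C\Di
\]
by \eqref{column}.
\end{proof}

Since $\int_t^{t+1}\Di\le\En(t)$, we deduce that, for some $\gamma_0>0$,
\begin{equation}\label{Edecay}
\En(t)\le Ce^{-2\gamma_0t},\qquad\int_t^\infty\|p-p_\infty\|_{L^1}\,ds\le C\sum_{j\ge0}\En(t+j)^{1/2}\le Ce^{-\gamma_0t}.
\end{equation}

In the next two subsections, $0<\eps\le1$ and $\delta_j=2^{-j-2}\eps$, so that $\sum_{j\ge0}2\delta_j=\eps$. We use De Giorgi's iteration lemma in the following form: for $K,\alpha>0$,
\begin{equation}\label{DG}
Y_{j+1}\le C\delta_j^{-K}Y_j^{1+\alpha}\quad\text{and}\quad Y_0\le c\,\eps^{K/\alpha}\qquad\Longrightarrow\qquad Y_j\to0 ,
\end{equation}
where $Y_j\ge0$ and $c=c(C,K,\alpha)$.

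\subsection{The region below the equilibrium level fills}
For $z\le\bar h$, let $V(z,t)=\int(1-\chi(t))(z-x_n)_+$. This is non-decreasing in $z$ and non-increasing in $t$, and $V(\bar h,t)\le\En(t)$. Given $0<\delta\le1$, let $\eta=(z-\delta-\phi)_+$. By \eqref{lyap}, and because $p=0$ where $\chi<1$,
\[
\int\beta\chi|\nabla\eta|^2=-\p_tV(z-\delta,t),\qquad\int(1-\chi)|\nabla\eta|^2=\int_{x_n<z-\delta}(1-\chi)\le\frac{V(z,t)}\delta .
\]
Hence there is a regular time $s\in(t,t+\delta)$ at which $\|\nabla\eta\|_{L^2}^2\le CV(z,t)/\delta$.

As $\eta=0$ for $x_n>\bar h$, Sobolev's inequality gives $\|\eta\|_{L^q}\le C\|\nabla\eta\|_{L^2}$ for some $q=q(n)>2$. Moreover, $\eta\ge\delta$ on $\{\chi<1,\ x_n<z-2\delta\}$. Thus
\[
V(z-2\delta,t+\delta)\le V(z-2\delta,s)\le C\delta^{-q}\|\eta(s)\|_{L^q}^q\le C\big(\delta^{-3}V(z,t)\big)^{q/2}.
\]
We iterate from $z=\bar h$. By \eqref{DG}, $V(\bar h-\eps,t+1)=0$ as soon as $\En(t)\le c\,\eps^{3q/(q-2)}$. With \eqref{Edecay}, this proves the first half of \eqref{front}.

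\subsection{The region above the equilibrium level dries}
Isolated drops need time to fall, so we use descending levels. Fix $t_0$, and for $t\ge t_0$ set
\[
r(t)=\big(b-\bar h-\tfrac12\beta_0(t-t_0)\big)_+ .
\]
For $z\ge\bar h$, define $A(z,t)=\{x_n>z+r(t)\}$ and
\[
M(z,t)=\int\chi\,(x_n-z-r(t))_+,\qquad Z(z)=\int_{t_0}^\infty\!\!\int_{A(z,t)}p\,dx\,dt .
\]
Then $M(z,t_0)=0$. By \eqref{lyap}, and since $\phi\ge x_n$,
\[
\p_tM\le\frac{\beta_0}2\int_{A(z,t)}\chi-\beta_0\int_{A(z,t)}\big(\chi+2\p_np+|\nabla p|^2\big).
\]
Integrating in time, we obtain
\begin{equation}\label{cacc}
\sup_{t\ge t_0}M(z,t)+\int_{t_0}^\infty\!\!\int_{A(z,t)}(\chi+|\nabla p|^2)\,dx\,dt\le C\int_{t_0}^\infty\!\!\int_\TT p(x',z+r(t),t)\,dx'dt .
\end{equation}

By averaging, there is $z'\in(z,z+\delta)$ for which the right-hand side of \eqref{cacc}, with $z'$ in place of $z$, is at most $CZ(z)/\delta$. Let $A=A(z+2\delta,t)$. Then
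\[
|A\cap\{p>0\}|\le M(z',t)/\delta\le CZ(z)/\delta^2 .
\]
Since $p=0$ for $x_n>b$, we have $\|p\|_{L^{n/(n-1)}(A)}\le C\|\nabla p\|_{L^1(A)}$, with $C$ independent of the level. Also $|\nabla p|\le\chi+|\nabla p|^2$ a.e. H\"older's inequality gives
\[
\int_Ap\le C\big(Z(z)/\delta^2\big)^{1/n}\int_A(\chi+|\nabla p|^2).
\]
Integrating in time and using \eqref{cacc} at $z'$, we find that
\[
Z(z+2\delta)\le C\delta^{-1-2/n}Z(z)^{1+1/n}.
\]
By \eqref{Edecay}, $Z(\bar h)\le Ce^{-\gamma_0t_0}$. Hence \eqref{DG} gives $Z(\bar h+\eps)=0$ as soon as $e^{-\gamma_0t_0}\le c\,\eps^{n+2}$. Then \eqref{cacc} shows that $M(z,\cdot)=0$ for a.e.\ $z>\bar h+\eps$. Thus $\chi(t)=0$ above $\bar h+\eps$ for $t\ge t_0+2(b-\bar h)/\beta_0$. This completes the proof of \eqref{front}. So far we have used only the bounds $\beta_0\le\beta\le\beta_1$.

\subsection{Eventual regularity and the rate $\lambda$}
Let $\bar h>m$, $\rho=(\bar h-m)/3$, and $0<\eps<\rho/2$. For large $t$, \eqref{front} and \eqref{pbounds} give
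\[
\one_{\{x_n<\bar h-\eps\}}\le\chi\le\one_{\{x_n<\bar h+\eps\}},\qquad|p-p_\infty|\le\eps\qquad\text{on }[t-2\rho,t].
\]
Let $w=w_{t-2\rho,t}$. In $\{x_n>\bar h+\eps-2\rho\}$ we have $\chi_{t-2\rho,t}=0$. There,
\[
\Delta w=\one_{\{w>0\}}=\chi(t),\qquad\big|w-\tfrac12(\bar h-x_n)_+^2\big|\le2\rho\eps .
\]
The last difference is harmonic for $|x_n-\bar h+\rho|<\rho/2$. Hence $|\nabla w+\rho e_n|\le C\eps$ on $\{x_n=\bar h-\rho\}$. For small $\eps$, Lemma \ref{cone} applies with $L=1$, and $\chi(t)=\one_{\Omega_{h(t)}}$ with $h(t)$ $1$-Lipschitz. By Lemma \ref{smoothing}, $h(t)$ is analytic and
\begin{equation}\label{CkE}
\|h(t)-\bar h\|_{C^k}\le C_k\int_{t-2\rho}^t\|\nabla'p\|_{L^2}\,ds\le C_k\,\En(t-2\rho)^{1/2}.
\end{equation}
Since $\min h(t)>m$, $h(t)$ is admissible. As in Section \ref{secreg}, $h$ is a classical solution.

Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,m+\rho]$ and $\vartheta(\bar h)=1$. When $\|h-\bar h\|_{C^1}$ is small, the map $\Psi(x)=x+\vartheta(x_n)(h(x')-\bar h)e_n$ is a diffeomorphism from $\Omega_{\bar h}$ onto $\Omega_h$, and $\beta\circ\Psi=\beta$. The function $\phi\circ\Psi-\bar h$ has trace $h-\bar h$ on $\{x_n=\bar h\}$. Using it in \eqref{lambda}, we obtain
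\begin{equation}\label{sharpE}
\frac d{dt}\En=-\Di\le-2\lambda\big(1-C\|h-\bar h\|_{C^1}\big)\En .
\end{equation}
By \eqref{Edecay} and \eqref{CkE}, $\|h-\bar h\|_{C^1}$ is integrable at infinity. Hence $\En(t)\le Ce^{-2\lambda t}$, and \eqref{CkE} gives \eqref{sharpdecay}.

\subsection{Optimality of the rate}
Let $\Phi$ be a minimizer in \eqref{lambda}. It solves $\div(\beta\nabla\Phi)=0$, with zero flux on $\Gb$ and $\p_n\Phi=\lambda\Phi$ on $\{x_n=\bar h\}$. By analytic boundary regularity, it extends harmonically a little above that level.

Take $h_0=\bar h+\eps\Phi(\cdot,\bar h)$ with $\eps$ small. By Lemma \ref{pressure}, $|\phi-\bar h|\le C\eps$ in the fluid. Hence $|\nabla p+e_n|\le C\eps$ on $\{x_n=\bar h-\rho\}$. Lemma \ref{criterion} with $t_1=0$ gives $T^*=\infty$ and $\|h-\bar h\|_{C^1}\le C\eps$. By \eqref{sharpE}, $\En(t)\le C\eps^2e^{-3\lambda t/2}$.

Following Richardson's use of harmonic moments \cite{Ri}, set $I(t)=\int(\chi-\chi_\infty)\Phi$. We have $\nabla p_\infty+\chi_\infty e_n=0$ and $\int\beta\nabla(p-p_\infty)\cdot\nabla\Phi=0$. Therefore (\ref{weak}b) gives
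\[
|I'+\lambda I|=\Big|\int(\chi-\chi_\infty)(\lambda\Phi-\p_n\Phi)\Big|\le C\En .
\]
Since $I(0)=\eps+O(\eps^2)$, it follows that $I(t)\ge(\eps-C\eps^2)e^{-\lambda t}$. Finally, $|I|\le C\|h-\bar h\|_{L^2}$. \qed

\section{Proof of Theorem \ref{singular}: Collision and turning}
Here $n=2$ and $\beta$ is two-valued, with $\beta^+=1$.

\subsection{Collision with the permeability interface}
We arrange for the collision to take place over a flat piece of $\Gp$, where \eqref{dual} is available. We identify $\TT$ with $[-\pi,\pi]$.

\medskip\noindent\emph{Step 1: a limiting configuration.}
Choose smooth periodic functions $f_1$, $g_1$ and $\zeta$ of $x_1$, none identically zero, as follows. The function $f_1\le0$ vanishes on $[-2,2]$. The function $g_1\ge0$ vanishes exactly on $[-1,1]$. The function $\zeta\ge0$ is supported in $[-1,1]$.

Let $\Lambda$ be the Dirichlet-to-Neumann map of the Laplacian in $\TT\times(-2,0)$, with zero flux on $\Gb$. By Hopf's lemma, $\Lambda f_1>0$ on $[-1,1]$. Fix $\kappa>0$ so small that $g=f_1+\kappa g_1$ has mean $\bar g<0$ and satisfies $\int_\TT\zeta\Lambda g>0$. For $\delta>0$ set
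\[
F=\delta(f_1-\bar g),\qquad h_*=\delta(g-\bar g),\qquad\phi_*=p_{h_*}+x_2,\qquad\Sigma=\Gp\cap\{|x_1|\ge2\}.
\]
Then $h_*\ge F$, with equality exactly on $[-1,1]$. We claim that, for small $\delta$,
\begin{itemize}
\item[(A)] every Lipschitz function $h>F$ is admissible;
\item[(B)] $Q:=\int_{\Omega_{h_*}}\beta\nabla\phi_*\cdot\nabla\zeta>0$;
\item[(C)] $\beta|\nabla\phi_*|\le1/4$ on a neighbourhood $\mathcal N\Subset\Omega_{h_*}$ of $\Sigma$.
\end{itemize}

For (A), Schauder estimates give $|\nabla p_F+e_2|\le C\delta$ in $\Omega^-$. Hence $p_F\ge0$. Moreover, $\div(\beta\nabla(p_F+x_2))$ is a measure on $\Gp$ with density $1+O(\delta)>0$. Thus $p_h-p_F$ is a non-trivial supersolution in $\Omega_h$, which vanishes on the graph of $h$ and has zero flux on $\Gb$. It is therefore positive in $\Omega_h$. Recall also that $p_h>0$ on $\Gb$.

For (B), note that $\phi_*/\delta$ solves a uniformly elliptic problem in uniformly Lipschitz domains, with the fixed boundary values $g-\bar g$. It is bounded in $H^1$. By the De Giorgi--Nash theorem, it is also bounded in $C^\alpha$ up to the boundary, for some $\alpha>0$. As $\delta\to0$, it converges to the harmonic extension of $g-\bar g$ to $\TT\times(-2,0)$, and the gradients, extended by zero, converge weakly in $L^2$. Hence $Q/\delta\to\beta^-\int_\TT\zeta\Lambda g>0$.

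For (C), the balls of radius $c\delta$ centred on $\Sigma$ lie in $\Omega_{h_*}$, and the oscillation of $\phi_*$ on each of them is at most $C\delta^{1+\alpha}$. For a transmission problem across a smooth curve, the gradient in $B_{1/2}$ is bounded by a constant times the oscillation in $B_1$; see for example \cite{LV}. After rescaling, this gives $|\nabla\phi_*|\le C\delta^\alpha$ near $\Sigma$.

\medskip\noindent\emph{Step 2: the lifespan is short.}
Fix such a $\delta$, and let $h_0=h_*+\eps\cos x_1$. For small $\eps>0$, this function is smooth, has zero mean, and lies above $F$. It is admissible by (A). We claim that there is $\tau>0$ such that, for $\eps<\tau$ and $t<\min(\tau,T^*)$,
\begin{equation}\label{persist}
\beta|\nabla\phi|\le\frac12\ \text{ on }\mathcal N,\qquad\int_{\Omega_{h(t)}}\beta\nabla\phi\cdot\nabla\zeta\ge\frac Q2 .
\end{equation}
Indeed, $h(t)\ge h_*-\eps-t$ by \eqref{freefall}, and $h(t)$ has the same mean as $h_*$. Hence $h(t)\to h_*$ in $L^1$ as $\eps,t\to0$, and Lemma \ref{continuity} applies. It gives weak $H^1$ convergence of the pressures. By the gradient estimate just quoted, it also gives uniform convergence of their gradients on $\mathcal N$. So \eqref{persist} follows from (B) and (C).

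By (\ref{weak}b) and \eqref{persist},
\[
0<\int_\TT(h(t)-F)\zeta\le\eps\int_\TT\zeta-\frac Q2\,t\qquad\text{for }t<\min(\tau,T^*).
\]
Therefore $T^*\le C\eps<\tau$ if $\eps$ is small.

\medskip\noindent\emph{Step 3: the solution ends in a collision.}
Suppose that $\min(h(t)-F)$ does not tend to zero. By \eqref{freefall}, there is then $\eta>0$ with $h\ge F+2\eta$ on $[0,T^*)$.

For $0<t<T^*$, the function $v=\beta\p_2\phi$ solves \eqref{dual} in $\Omega_{h(t)}\setminus\Sigma$, because $\Gp\setminus\Sigma$ is horizontal. By \eqref{persist}, $\tilde v=\max(v,1/2)$ is constant near $\Sigma$. It is thus a subsolution of \eqref{dual} in all of $\Omega_{h(t)}$. It equals $1/2$ on $\Gb$ and is at most $1$ on $\Gamma(t)$, so $\tilde v\le1$.

In the fixed domain $\Omega_{F+2\eta}$, compare $\tilde v$ with the solution of \eqref{dual} that equals $1/2$ on the bottom and $1$ on the top. This gives $\p_2p=v-1\le-c_0<0$ on $\{x_2=F+\eta\}$, uniformly in time. Interior estimates bound $\nabla p$ on the same curve. By Lemma \ref{criterion}, the slope stays bounded. Hence $h(t)$ converges to a Lipschitz function $h(T^*)>F$, which is admissible by (A). By Lemma \ref{continuity}, none of the alternatives \eqref{alternatives} occurs. This contradicts $T^*<\infty$.

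Finally, $\bar h=0<-\delta\bar g=m$. By \eqref{front}, every global weak solution vanishes on $\Omega^-\cap\{x_2>m/2\}$ for large $t$. This proves (a).

\subsection{Turning}
We first construct a vertical wall whose speed increases with height.

\medskip\noindent\emph{Step 1: the pressure on a wall.}
We may assume that $F(0)=m$. Choose $\ell>0$ so small that $F<m$ somewhere in $(0,2\pi-\ell)$. Let $\Omega$ be the subgraph of the step function that equals $a=m+1/\beta^-$ on $[-\ell,0]$ and equals $b$ elsewhere. Here $b$ is chosen so that the mean is $\bar h$. As $\beta^-\to\infty$, $b$ tends to some $b_\infty>m$. We claim that, for all large $\beta^-$,
\begin{equation}\label{wall}
\p_2\p_1p_\Omega(0^+,z)>0\qquad\text{for some }z\in(a,b).
\end{equation}

It suffices to prove this along a subsequence of any sequence $\beta^-\to\infty$. The function $\phi_\Omega=p_\Omega+x_2$ minimizes $\int\beta|\nabla\phi|^2$ among functions equal to $x_2$ outside $\Omega$. The competitor $\max(x_2,m)$ shows that the minimum is bounded independently of $\beta^-$. The maximum principle gives $\max(a,x_2)\le\phi_\Omega\le\max(b,x_2)$.

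Along a subsequence, $\phi_\Omega\rightharpoonup\phi^\infty$ in $H^1(\DD)$. The limit equals a constant $c_*$ in $\Omega^-$, equals $x_2$ in $[-\ell,0]\times(m,R)$, and is harmonic in
\[
U=\{0<x_1<2\pi-\ell,\ F(x_1)<x_2<b_\infty\}.
\]
Let $(r,\theta)$ be polar coordinates centred at $(0,m)$. Every small circle about this point meets both $\Omega^-$ and $[-\ell,0]\times(m,R)$ in arcs. If $c_*\ne m$, the integral of $|\nabla\phi^\infty|^2$ over the circle of radius $r$ is at least $c/r$ for a.e.\ small $r$. This contradicts $\phi^\infty\in H^1$, so $c_*=m$.

The function $p^\infty=\phi^\infty-x_2\ge(m-x_2)_+$ is bounded. It is positive in $U$, by the choice of $\ell$. It vanishes on the wall $x_1=0$, and equals $m-F(x_1)\le Cx_1^{3/2}$ on $\Gp$. Near $(0,m)$, the set $U$ lies in the sector $-\pi/12<\theta<\pi/2$. In this sector, the harmonic function $r^{3/2}\cos(\frac32(\theta-\frac\pi5))$ is at least $c\,r^{3/2}$. By comparison, $p^\infty\le Cr^{3/2}$. Hopf's lemma and the boundary gradient estimate now give
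\[
0<\p_1p^\infty(0^+,m+r)\le Cr^{1/2}\qquad\text{for small }r>0.
\]
Hence $\p_2\p_1p^\infty(0^+,z)>0$ for some $z\in(m,b_\infty)$. By odd reflection, $p_\Omega\to p^\infty$ smoothly up to the wall near $(0,z)$. This proves \eqref{wall}.

\medskip\noindent\emph{Step 2: the wall overturns.}
Fix such a $\beta^-$, and let $(\chi,p)$ be a global weak solution with datum $\one_\Omega$. Let $\eta\ge0$ be smooth and supported close to $(0,z)$, with $\eta(0,z)>0$. Set
\[
J(t)=\int\chi(t)\,\p_2\eta .
\]
Then $J(0)=0$. By Lemmas \ref{pressure} and \ref{baiocchi}, $\chi(t)=1$ on any given compact subset of $\Omega\cup\Gb$ for small $t$. Lemma \ref{continuity} therefore gives, as $t\downarrow0$ through regular times,
\[
J'(t)\longrightarrow-\int_\Omega(\nabla p_\Omega+e_2)\cdot\nabla\p_2\eta=-\int_\RR\eta(0,x_2)\,\p_2\p_1p_\Omega(0^+,x_2)\,dx_2<0 .
\]
Thus $J(t_1)<0$ for some $t_1>0$.

Let $h_0$ be a mollification of the step function. It has mean $\bar h$, and $m<a\le h_0\le b$. By Lemmas \ref{pressure} and \ref{stability}, if the mollification scale is small, the weak solution $\tilde\chi$ with datum $\one_{\Omega_{h_0}}$ satisfies $\int\tilde\chi(t_1)\p_2\eta<0$. For a subgraph, however,
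\[
\int\one_{\Omega_h}\,\p_2\eta=\int_\TT\eta(x_1,h(x_1))\,dx_1\ge0 .
\]
Hence $T^*\le t_1$. Since $\min h_0>m$, Theorem \ref{local} shows that the slope is unbounded as $t\uparrow T^*$. This proves (b). \qed

\begin{thebibliography}{99}\small

\bibitem{AK} T. Alazard and H. Koch. The Hele-Shaw semi-flow. arXiv:2312.13678.

\bibitem{AMS} T. Alazard, N. Meunier, and D. Smets. Lyapunov functions, identities and the Cauchy problem for the Hele-Shaw equation. \emph{Comm. Math. Phys.}, 377:1421--1459, 2020.

\bibitem{AG} D. Alonso-Or\'an and R. Granero-Belinch\'on. Global existence and decay of the inhomogeneous Muskat problem with Lipschitz initial data. arXiv:2108.11111.

\bibitem{AL} H. W. Alt and S. Luckhaus. Quasilinear elliptic-parabolic differential equations. \emph{Math. Z.}, 183:311--341, 1983.

\bibitem{Ba} C. Baiocchi. Su un problema di frontiera libera connesso a questioni di idraulica. \emph{Ann. Mat. Pura Appl.}, 92:107--127, 1972.

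\bibitem{BCG} L. C. Berselli, D. C\'ordoba, and R. Granero-Belinch\'on. Local solvability and turning for the inhomogeneous Muskat problem. \emph{Interfaces Free Bound.}, 16:175--213, 2014.

\bibitem{Ca} L. A. Caffarelli. The obstacle problem revisited. \emph{J. Fourier Anal. Appl.}, 4:383--402, 1998.

\bibitem{CS} L. Caffarelli and S. Salsa. \emph{A Geometric Approach to Free Boundary Problems}. Grad. Stud. Math. 68, Amer. Math. Soc., 2005.

\bibitem{Car} J. Carrillo. On the uniqueness of the solution of the evolution dam problem. \emph{Nonlinear Anal.}, 22:573--607, 1994.

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and M. L\'opez-Fern\'andez. Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.}, 175:909--948, 2012.

\bibitem{CGS} C. H. A. Cheng, R. Granero-Belinch\'on, and S. Shkoller. Well-posedness of the Muskat problem with $H^2$ initial data. \emph{Adv. Math.}, 286:32--104, 2016.

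\bibitem{DS} D. De Silva and O. Savin. A note on higher regularity boundary Harnack inequality. \emph{Discrete Contin. Dyn. Syst.}, 35:6155--6163, 2015.

\bibitem{DGN} H. Dong, F. Gancedo, and H. Q. Nguyen. Global well-posedness for the one-phase Muskat problem. \emph{Comm. Pure Appl. Math.}, 76:3912--3967, 2023.

\bibitem{DGN3} H. Dong, F. Gancedo, and H. Q. Nguyen. Global well-posedness for the one-phase Muskat problem in 3D. arXiv:2308.14230.

\bibitem{EJ} C. M. Elliott and V. Janovsk\'y. A variational inequality approach to Hele-Shaw flow with a moving boundary. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 88:93--107, 1981.

\bibitem{Gi} G. Gilardi. A new approach to evolution free boundary problems. \emph{Comm. Partial Differential Equations}, 4:1099--1122, 1979.

\bibitem{GG} J. G\'omez-Serrano and R. Granero-Belinch\'on. On turning waves for the inhomogeneous Muskat problem: a computer-assisted proof. \emph{Nonlinearity}, 27:1471--1498, 2014.

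\bibitem{GS} R. Granero-Belinch\'on and S. Shkoller. Well-posedness and decay to equilibrium for the Muskat problem with discontinuous permeability. \emph{Trans. Amer. Math. Soc.}, 372:2255--2286, 2019. arXiv:1611.06147.

\bibitem{GKM} N. Guillen, I. Kim, and A. Mellet. A Hele-Shaw limit without monotonicity. \emph{Arch. Ration. Mech. Anal.}, 243:829--868, 2022.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg. Regularity in free boundary problems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4:373--391, 1977.

\bibitem{LV} Y. Y. Li and M. Vogelius. Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients. \emph{Arch. Ration. Mech. Anal.}, 153:91--151, 2000.

\bibitem{MRS} B. Maury, A. Roudneff-Chupin, and F. Santambrogio. A macroscopic crowd motion model of gradient flow type. \emph{Math. Models Methods Appl. Sci.}, 20:1787--1821, 2010.

\bibitem{Ng} H. Q. Nguyen. Coercivity of the Dirichlet-to-Neumann operator and applications to the Muskat problem. arXiv:2206.02321.

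\bibitem{NP} H. Q. Nguyen and B. Pausader. A paradifferential approach for well-posedness of the Muskat problem. \emph{Arch. Ration. Mech. Anal.}, 237:35--100, 2020.

\bibitem{PS} N. Patel and N. Shankar. Global results for the inhomogeneous Muskat problem. arXiv:2102.07754.

\bibitem{Ri} S. Richardson. Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel. \emph{J. Fluid Mech.}, 56:609--618, 1972.

\end{thebibliography}
\end{document}
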